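\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\gr}{\operatorname{gr}}

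\begin{document}

\title{Algebraic independence of the limits of rational iterations\\ from the values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a quadratically convergent rational iteration of degree two with algebraic data, in any number of variables, cannot compute $e$ or any other transcendental value of an $E$-function. More generally, the limits of all the superlinearly convergent rational iterations whose precision keeps pace with the height generate a field which is linearly disjoint, over $\Qb$, from the field of values of $E$-functions. The same holds for the values of Mahler functions attached to such iterations.

As applications, we show that $e$ and Cahen's constant are algebraically independent, and that the greedy Egyptian fraction of a transcendental value of an $E$-function cannot follow a polynomial recurrence.
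\end{abstract}

\section{Introduction}

This article is concerned with the numbers computed by iterations of the form
\begin{equation}\label{iteration}
x_{k+1}=\Phi(x_k),\qquad \Phi=\left(\frac{\varphi_1}{\varphi_0},\dots,\frac{\varphi_r}{\varphi_0}\right),
\end{equation}
where $\varphi_0,\dots,\varphi_r\in\Qb[X_1,\dots,X_r]$ and $x_0\in\Qb^{\,r}$. The \emph{degree} of the iteration is $\max_i\deg\varphi_i$. By a \emph{convergent orbit} we always mean a sequence~\eqref{iteration} which tends to a point $x_\infty\in\C^r$, with $\varphi_0$ vanishing neither at the points $x_k$ nor at $x_\infty$. The orbit \emph{has order} $\delta>1$ if, for some $c>0$ and all large $k$,
\begin{equation}\label{order}
|x_k-x_\infty|\leq\exp(-c\,\delta^k).
\end{equation}
Thus quadratic convergence in the usual sense implies order $2$.

The oldest example is Heron's algorithm for square roots, which has degree and order $2$. In one variable the limit is necessarily algebraic. In several variables the fixed points of $\Phi$ may fill a subvariety, and transcendental limits appear. Their arithmetic belongs to the domain of Mahler's method~\cite{Mahler}, which was extended from the transformations $z\mapsto z^d$ to more general ones in~\cite{Becker,Topfer,Zorin}.

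The constants of classical analysis also admit fast algorithms: those of Brent and Salamin~\cite{Brent,Salamin} compute $\pi$, logarithms and exponentials from the arithmetic-geometric mean. But they extract a square root at each step. It is natural to ask whether a number such as $e$ can be reached by a fast iteration which is purely rational; see~\cite[Chapter~8]{BB} for this circle of ideas. We answer this question in the negative for all the iterations whose order equals their degree, and for all the transcendental values of $E$-functions.

Recall that an \emph{$E$-function} is a series $\sum_{n\geq0}a_nz^n/n!\in\Qb[[z]]$ which satisfies a non-zero linear differential equation over $\Qb(z)$, and for which the conjugates of $a_n$ and a common denominator of $a_0,\dots,a_n$ are bounded by $C^{n+1}$, for some constant $C$. Examples are $e^z$, $\sin z$ and the Bessel function $J_0(z)$. We denote by $\bE$ the field generated by the values of all $E$-functions at algebraic points. The following statement is a special case of Theorem~\ref{theo_orbits} below.

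\begin{theorem*}
If an iteration of degree $d\geq2$ has a convergent orbit of order $d$, then each coordinate of the limit is either an algebraic number or transcendental over $\bE$.
\end{theorem*}

Much is known about each of the two families of numbers taken separately. The algebraic relations between values of $E$-functions are described by the Siegel--Shidlovskii theorem~\cite{Shidlovskii} and its refinement by Beukers~\cite{Beukers}. For classical Mahler functions, Adamczewski and Faverjon~\cite{AF_disjoint} have recently proved that values belonging to independent parameters are linearly disjoint.

To compare the two families, the available tools were measures of approximation. Values of $E$-functions are not Liouville numbers~\cite{FR_Liouville}, and they satisfy measures of algebraic independence~\cite{AF_Siegel}. When the coefficients and the point are rational, the irrational values have irrationality exponent $2$~\cite{FR_Roth}. Such results separate $\bE$ from numbers with abnormally good approximations. However, values of Mahler functions satisfy measures of the same shape~\cite{Topfer,AF_Liouville}, so a different argument is needed. We have not found in the literature even the irrationality of $e+\mathcal C$, where $\mathcal C$ is Cahen's constant (see Example~\ref{ex_Cahen}).

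Our proof has two parts. First, a relation between $x_\infty$ and $\bE$ places the whole orbit on a hypersurface, so that only few linear conditions are needed to make a polynomial very small along the orbit. Counts of this kind are familiar in Mahler's method; compare also~\cite{CZ}. Here the conditions have coefficients in $\bE$. In the second part we solve them approximately in algebraic integers, while keeping the polynomial non-zero at a prescribed point of the orbit. For this we use a form of Chudnovsky's graded Pad\'e approximations~\cite{Chudnovsky}, which were developed by Zudilin~\cite{Zudilin} and by Fischler and Rivoal~\cite{FR_Roth}. In~\cite{FR_Roth} the obstructions to the multiplicity estimate are shown not to exist. In our setting they may exist, and we work inside the worst of them, in the manner of Faltings and W\"ustholz~\cite{FW}.

The plan is the following. Section~\ref{sec_results} contains the statements and some examples, and Section~\ref{sec_greedy} an application to Egyptian fractions. The multiplicity estimate is proved in Section~\ref{sec_mult} and used in Section~\ref{sec_aux} to construct the approximate solutions. The linear conditions are counted in Section~\ref{sec_small}. The main theorems are proved in Section~\ref{sec_proofs}.

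\section{Notation and results}\label{sec_results}

We regard $\Qb$ as a subfield of $\C$. For a complex vector or matrix $x$, we write $|x|$ for the largest modulus of its entries. If the entries are algebraic, $\|x\|$ is the largest modulus of their conjugates, and $h(x)$ is the absolute logarithmic Weil height of the projective point $(1:x)$. We put $x\cdot y=\sum x_iy_i$.

Let $K$ be a number field of degree $\kappa$ and let $x\in K^r$. Then $|x|\leq e^{\kappa h(x)}$. If $P\in\OK[X_1,\dots,X_r]$ has degree at most $D$ and at most $N$ terms, and if $P(x)\neq0$, then Liouville's inequality gives
\begin{equation}\label{Liouville}
\log|P(x)|\geq-\kappa\bigl(Dh(x)+\log\|P\|+\log N\bigr),
\end{equation}
where $\|P\|$ refers to the vector of coefficients.

Two $\Qb$-subalgebras of $\C$ are \emph{linearly disjoint} if multiplication is injective on their tensor product over $\Qb$. This property passes to the fields of fractions.

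\begin{definition}
A convergent orbit is \emph{efficient} if there is $\delta>1$ such that it has order $\delta$ and $h(x_k)=O(\delta^k)$.
\end{definition}

For an iteration of degree $d\geq2$ we have $h(x_{k+1})\leq d\,h(x_k)+O(1)$, hence $h(x_k)=O(d^k)$. So its orbits of order $d$ are efficient. Our first main result is the following.

\begin{theorem}\label{theo_orbits}
\begin{enumerate}
\item Let $\bL$ be the field generated over $\Qb$ by the coordinates of the limits of all the efficient orbits, of all iterations~\eqref{iteration} in any number of variables. Then $\bL$ and $\bE$ are linearly disjoint.
\item If a convergent orbit has order $\delta$, and some coordinate of its limit is transcendental but algebraic over $\bE$, then $h(x_k)/\delta^k\to\infty$.
\end{enumerate}
\end{theorem}

No assumption is made on the Zariski closure of the orbit, on the fixed locus of $\Phi$ or on the differential of $\Phi$ at $x_\infty$.

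\begin{corollary}\label{cor_add}
For all $\eta_1,\dots,\eta_s\in\bL$ and $\xi_1,\dots,\xi_t\in\bE$ one has
$$
\trdeg_\Q\Q(\eta_1,\dots,\eta_s,\xi_1,\dots,\xi_t)=\trdeg_\Q\Q(\eta_1,\dots,\eta_s)+\trdeg_\Q\Q(\xi_1,\dots,\xi_t).
$$
In particular, $e^\beta$ is transcendental over $\bL$ for every non-zero algebraic $\beta$.
\end{corollary}

We can also treat linear functional equations over an iteration. Let $(x_k)$ be an efficient orbit of $\Phi$ with limit $0$. Let $f$ be a column of power series in $z=(z_1,\dots,z_r)$, convergent near $0$ and with coefficients in a number field, such that
\begin{equation}\label{system}
f(z)=A(z)f(\Phi(z)).
\end{equation}
Here $A$ is a square matrix over $\Qb(z)$, which we assume to be defined at every $x_k$. Then the vector
\begin{equation}\label{value}
f(x_0)=A(x_0)\cdots A(x_{k-1})f(x_k)
\end{equation}
is well defined for large $k$ and does not depend on $k$. We call its coordinates \emph{Mahler values along an efficient orbit}. Inhomogeneous systems are covered by adding the function $1$ to $f$.

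\begin{theorem}\label{theo_Mahler}
The field generated over $\bL$ by all the Mahler values along efficient orbits is linearly disjoint from $\bE$.
\end{theorem}

In one variable, if $\deg\Phi=\ord_0\Phi\geq2$, then every algebraic orbit tending to $0$ is efficient. In this case the transcendence degree over $\Q$ has been studied, and we obtain the next statement.

\begin{corollary}\label{cor_onevar}
Let $\Phi\in\Qb(z)$ satisfy $\deg\Phi=\ord_0\Phi\geq2$. Let $f$ be a column of convergent power series over a number field, with $f(0)=0$, such that
$$
a(z)f(z)=A(z)f(\Phi(z))+b(z),
$$
where $a$ and the entries of $A$ and $b$ lie in $\Qb[z]$. Let $\alpha$ be an algebraic point of the disc of convergence, whose orbit tends to $0$ and avoids the poles of $\Phi$ and the zeros of $z\,a(z)\det A(z)$. Then
$$
\trdeg_\bE\bE(f(\alpha))\geq\trdeg_{\C(z)}\C(z,f(z)).
$$
\end{corollary}

Indeed, the same inequality with $\Q$ in place of $\bE$ is proved in~\cite[Theorem~10]{Zorin} (see~\cite{Topfer} for algebraically independent functions), and Theorem~\ref{theo_Mahler} allows us to replace $\Q$ by $\bE$.

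Theorems~\ref{theo_orbits} and~\ref{theo_Mahler} follow from a criterion in which there is no functional equation.

\begin{definition}\label{def_rapid}
Let $\cH\subset[1,\infty)$ be an unbounded set. A number $\eta\in\C$ is \emph{$\cH$-rapid} if there are a number field $K$, an integer $r\geq1$, points $y_H\in K^r$ for $H\in\cH$, and polynomials $Q_1,Q_2,\dots\in K[X_1,\dots,X_r]$ such that
\begin{enumerate}
\item $h(y_H)=O(H)$ as $H\to\infty$ in $\cH$;
\item $\deg Q_j=O(j^{1+\varepsilon})$ for every $\varepsilon>0$;
\item for each $j$, one has $|\eta-Q_j(y_H)|\leq e^{-jH}$ for all sufficiently large $H\in\cH$.
\end{enumerate}
The set of $\cH$-rapid numbers is denoted by $\bR(\cH)$.
\end{definition}

By concatenating the points, we can use the same $K$ and the same $y_H$ for any finite set of $\cH$-rapid numbers. The polynomials $Q_{j+1}+\tilde Q_{j+1}$ and $Q_{j+1}\tilde Q_{j+1}$ then serve for a sum and for a product. So $\bR(\cH)$ is a $\Qb$-algebra.

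\begin{theorem}\label{theo_criterion}
For every unbounded set $\cH\subset[1,\infty)$, the algebra $\bR(\cH)$ is linearly disjoint from $\bE$.
\end{theorem}

\begin{example}\label{ex_Cahen}
Let $\Phi(z)=z^2/(1+z)$. The orbit of $1$ is $1,\frac12,\frac16,\frac1{42},\frac1{1806},\dots$, and \emph{Cahen's constant} is
$$
\mathcal C=1-\frac12+\frac16-\frac1{42}+\frac1{1806}-\cdots.
$$
It is the value at $1$, in the sense of~\eqref{value}, of the power series solution of $f(z)=z-f(\Phi(z))$. Davison and Shallit~\cite{DS} proved that $\mathcal C$ is transcendental. By Theorem~\ref{theo_Mahler}, it is transcendental over $\bE$. For instance, $\mathcal C+J_0(1)$ is transcendental, and the Lindemann--Weierstrass theorem shows that $\mathcal C$, $e$ and $e^{\sqrt2}$ are algebraically independent.
\end{example}

\begin{example}
Let $\ell$ be the arithmetic mean of $X_1,\dots,X_r$, and let $q_1,\dots,q_r$ be arbitrary quadratic forms over $\Qb$ in the differences $X_i-X_j$. The iteration
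$$
\Phi=\left(\ell+\frac{q_1}{\ell},\dots,\ell+\frac{q_r}{\ell}\right)
$$
has degree $2$. If $x_0$ is close enough to a non-zero point of the diagonal, the coordinates of $x_k$ converge quadratically to a common limit. For algebraic $x_0$, this limit is therefore algebraic or transcendental over $\bE$. The case $r=2$, $q_1=0$, $q_2=(X_1-X_2)^2/4$ is the compound of the arithmetic and contraharmonic means (see~\cite{Lehmer}).
\end{example}

\begin{remark}
Some hypothesis on the speed of convergence is necessary: the orbit of $(1,1,1)$ under $(t,u,s)\mapsto(t/(1+t),\,tu,\,s+tu)$ tends to $(0,0,e)$. We do not know whether the hypothesis on the height is necessary, and our method does not decide the case of an orbit of order $\delta$ whose height grows faster than $\delta^k$. Nor does it apply to $\pi$ or to logarithms, because the factorial decay of the coefficients of $E$-functions is essential in Section~\ref{sec_aux}.
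\end{remark}

\section{An application to greedy Egyptian fractions}\label{sec_greedy}

Let $\xi\in(0,1)$ be irrational. Subtracting at each step the largest possible unit fraction, we get the greedy (or Sylvester) expansion $\xi=\sum_{k\geq1}1/a_k$. It satisfies
\begin{equation}\label{greedy}
a_1\geq2,\qquad a_{k+1}\geq a_k^2-a_k+1,\qquad 0<\xi-\sum_{i<k}\frac1{a_i}\leq\frac2{a_k}.
\end{equation}
Theorem~\ref{theo_criterion} excludes polynomial recurrences between the $a_k$, even if they vary with $k$ and hold only on long intervals.

\begin{theorem}
Let $\xi\in(0,1)$ be transcendental and algebraic over $\bE$; for instance, $\xi=e-2$ or $\xi=\sin1$. Let $\mathcal P\subset\Q[X]$ be a finite set of polynomials of degree at least $2$. Then every sufficiently long interval of positive integers contains an index $k$ such that $a_{k+1}\neq P(a_k)$ for all $P\in\mathcal P$. In particular, the sequence $a_{k+1}-a_k^2+a_k$ is unbounded.
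\end{theorem}

\begin{proof}
Assume the contrary. As $\mathcal P$ is finite, a diagonal argument gives $P_1,P_2,\dots\in\mathcal P$ and an infinite set $\mathcal K$ of indices such that, for each $i$,
$$
a_{k+i}=(P_i\circ\dots\circ P_1)(a_k)\quad\text{for all large }k\in\mathcal K.
$$
Put $g_0(w)=w$ and $g_i(w)=1/(P_i\circ\dots\circ P_1)(1/w)$. The rational function $g_i$ vanishes at $0$ to order at least $2^i$.

Let $\cH=\{\log a_k: k\in\mathcal K,\ k\geq2\}$. For $H=\log a_k$, let $y_H=(s_k,w_k)$, where $s_k=\sum_{i<k}1/a_i$ and $w_k=1/a_k$. By~\eqref{greedy} we have $a_{i+1}\geq a_i^{3/2}$, so that $h(y_H)\leq\log(a_1\cdots a_k)\leq3H$. For fixed $j$ and large $k\in\mathcal K$, \eqref{greedy} also gives
$$
\xi=s_k+\sum_{i=0}^{j-1}g_i(w_k)+O(w_k^{j+1}).
$$
Let $Q_j(X_1,X_2)$ be the sum of $X_1$ and the Taylor polynomial of degree $j$ of $\sum_{i=0}^{j-1}g_i(X_2)$. Then $\xi-Q_j(y_H)=O(e^{-(j+1)H})$. Hence $\xi\in\bR(\cH)$. By Theorem~\ref{theo_criterion}, the powers of $\xi$ are linearly independent over $\bE$, which is a contradiction.
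\end{proof}

\section{Multiplicity estimate}\label{sec_mult}

We need a version of Shidlovskii's lemma for several simultaneous remainders. Estimates of this type are known, see~\cite[\S3]{FR_Roth} and the references there. We prove the exact form that we use, following the classical argument of~\cite[Chapter~3]{Shidlovskii}.

Let $K$ be a number field and $\cL=K[z,1/z]$. Let $\Gamma$ and $C$ be square matrices over $\cL$, of sizes $\nu$ and $q$. Let $\Psi$ be a $q\times\nu$ matrix over $K[[z]]$ such that
\begin{equation}\label{horizontal}
\Psi\Gamma=\Psi'+C\Psi.
\end{equation}
Fix an integer $g\geq1$ such that $z^g\Gamma$ and $z^gC$ have polynomial entries, and put
$$
\theta a=z^g(a'+\Gamma a),\qquad a\in K(z)^\nu.
$$
By~\eqref{horizontal} we have $\Psi\,\theta a=z^g(\Psi a)'+z^gC\Psi a$. Hence
\begin{equation}\label{order_kept}
\ord_0(\Psi\,\theta a)\geq\ord_0(\Psi a),
\end{equation}
where the order of a vector is the least order of its coordinates.

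\begin{lemma}\label{lem_mult}
There is a constant $c_1$ with the following property. Let $a\in K[z]^\nu$ be non-zero, of degree at most $n$, with $\ord_0(\Psi a)\geq T$. Let $\nu'$ be the dimension of the $K(z)$-span of $a,\theta a,\theta^2a,\dots$, let $\Omega$ be the matrix with columns $a,\theta a,\dots,\theta^{\nu'-1}a$, and let $\rho'$ be the rank of $\Psi\Omega$. Then $\Omega$ has rank $\nu'$, and each of its non-zero minors $\Delta$ of size $\nu'$ satisfies
$$
\rho'T-c_1\leq\ord_0\Delta\leq\deg\Delta\leq\nu'n+c_1.
$$
\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded independently of $a$, $n$ and $T$. As soon as $\theta^la$ lies in the span of the preceding vectors, this span is stable under $\theta$. So the columns of $\Omega$ form a basis of the span of all the $\theta^la$. Their entries are polynomials of degree at most $n+O(1)$, which gives the upper bound. For the lower bound we may assume $\rho'\geq1$.

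Write $\Delta=\det\Omega_I$, where $I$ is a set of $\nu'$ rows, and put $V=\Omega\,\Omega_I^{-1}$. We first show that the entries of $V$ are rational functions of bounded degree.

Fix an invertible matrix $Y$, holomorphic near $z=1$, with $Y'=-\Gamma Y$. Since $(Y^{-1}u)'=Y^{-1}(u'+\Gamma u)$, the span of the columns of $Y^{-1}\Omega$ over the field of meromorphic germs at $1$ is stable under differentiation. Its reduced echelon basis therefore has derivative zero. So this span has a basis formed by the columns of a constant matrix $Z$, and
$$
V=YZ\,\bigl((YZ)_I\bigr)^{-1}.
$$
By the formulas of Cramer and Cauchy--Binet, every entry $v$ of $V$ satisfies $vu_1=u_2$, where $u_1\neq0$ and $u_2$ are $\C$-linear combinations of the minors of $Y$. Fix a basis of the $\C(z)$-span of these minors in which they all have polynomial coordinates. Comparing in $vu_1=u_2$ a coordinate where $u_1$ is non-zero, we see that $v$ is a quotient of two polynomials of bounded degree.

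The matrix $\Psi V$ has rank $\rho'$. Let $\sigma$ be one of its non-zero minors of size $\rho'$. After multiplication by a suitable non-zero polynomial, $\sigma$ becomes a linear combination of minors of $\Psi$ with polynomial coefficients of bounded degree. These combinations form a fixed finite-dimensional space of power series, whose non-zero elements have only finitely many different orders. Hence $\ord_0\sigma$ is bounded from above.

Complete the $\rho'$ rows of $\Psi V$ which occur in $\sigma$ by $\nu'-\rho'$ rows of the identity matrix, so as to get a square matrix $S$ with $\det S=\pm\sigma$. Then $\rho'$ rows of $S\Omega_I$ are rows of $\Psi\Omega$, and have order at least $T$ by~\eqref{order_kept}. The other rows are polynomial. Therefore $\ord_0\sigma+\ord_0\Delta\geq\rho'T$.
\end{proof}

\section{Auxiliary construction}\label{sec_aux}

Consider a linear system with many more unknowns than equations. The box principle provides it with good approximate solutions in integers, whatever the coefficients are, but gives no control on their position. When the coefficients are values of $E$-functions, we can keep the solution off a prescribed hyperplane.

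\begin{proposition}\label{prop_aux}
Let $K$ be a number field and let $F=(F_1,\dots,F_m)$ be a column of $E$-functions in $K[[z]]$ with $F'=BF$, where $B$ has entries in $\cL=K[z,1/z]$. Let $\lambda\geq1$, $\mu\geq1$ and $N\geq20\lambda\mu$. Let $\Lambda$ be a $\mu\times N$ matrix whose entries are $K$-linear combinations of $F_1(1),\dots,F_m(1)$.

Then there are a non-zero vector $p_0\in K^N$ and a real number $H_0$ with the following property. For every $H\geq H_0$ and every $w\in\C^N$ with $p_0\cdot w\neq0$, there is $p\in\OK^N$ such that
$$
\|p\|\leq e^H,\qquad|\Lambda p|\leq e^{-\lambda H},\qquad p\cdot w\neq0.
$$
\end{proposition}

It is important that the condition on $N$ does not involve $m$.

\begin{proof}
\emph{Step 1. The module of auxiliary functions.}
Let $G$ be the $m\times m$ matrix defined by $G'=-GB$ and $G(1)=\mathrm{Id}$. It is holomorphic in the disc $|z-1|<1$, and its Taylor coefficients at $1$ have entries in $K$. As $(GF)'=0$, we have $G(z)F(z)=F(1)$.

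Let $\mathcal S_L$ be the $\cL$-module of functions on this disc generated by the monomials of degree at most $L$ in the entries of $G$. It is stable under differentiation. It is finitely generated and torsion-free over a principal ideal domain, hence free. Its rank $s_L$ satisfies $1\leq s_L\leq(L+1)^{m^2}$, so we can fix $L$ with $s_{L+1}\leq2s_L$.

Put $\cM=\mathcal S_L^N$ and $q=\mu s_{L+1}$. Let $\Xi$ be a $\mu\times q$ matrix whose columns form an $\cL$-basis of $\mathcal S_{L+1}^\mu$. Then $\Xi'=\Xi C$ for a $q\times q$ matrix $C$ over $\cL$.

Write $\Lambda=\sum_iF_i(1)\Lambda_i$, with matrices $\Lambda_i$ over $K$. For $P\in\cM$, define $\psi_j(P)\in\cL^q$ and $\psi(P)\in K((z))^q$ by
$$
\sum_iG_{ij}\Lambda_iP=\Xi\,\psi_j(P),\qquad\psi(P)=\sum_jF_j\,\psi_j(P).
$$
These maps are $\cL$-linear. From $GF=F(1)$ we get
\begin{equation}\label{evaluation}
\Lambda P(z)=\Xi(z)\,\psi(P)(z)\qquad(|z-1|<1).
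\end{equation}
Differentiating the definition of $\psi_j(P)$ and comparing coordinates in the basis $\Xi$, we find
$$
\psi_j(P')=\psi_j(P)'+C\psi_j(P)+\sum_lB_{lj}\psi_l(P).
$$
We multiply by $F_j$, sum over $j$ and use $F'=BF$. This gives
\begin{equation}\label{derivative}
\psi(P')=\psi(P)'+C\psi(P).
\end{equation}

\emph{Step 2. Choice of a submodule.}
Extend $\psi$ by linearity to the $K(z)$-span of $\cM$, which has dimension $Ns_L$. For a non-zero $K(z)$-subspace $\cN$ stable under differentiation, let $\rho(\cN)$ be the dimension of the $K((z))$-span of $\psi(\cN)$. Choose $\cN$ with the least possible ratio $\rho(\cN)/\dim\cN$ and, subject to this, with the least dimension. Put $\nu=\dim\cN$ and $\rho=\rho(\cN)$. Comparison with the whole space gives
\begin{equation}\label{slope}
\frac\rho\nu\leq\frac{q}{Ns_L}\leq\frac{2\mu}N\leq\frac1{10\lambda}.
\end{equation}
Every stable subspace $\cN'$ with $0\neq\cN'\subsetneq\cN$ has a strictly larger ratio, hence
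\begin{equation}\label{stable}
\frac{\rho(\cN')}{\dim\cN'}\geq\frac\rho\nu+\frac1{\nu^2}\geq\frac\rho\nu\left(1+\frac1{\nu^2}\right).
\end{equation}

The $\cL$-module $\cN\cap\cM$ is free of rank $\nu$ and stable under differentiation. Let $P_1,\dots,P_\nu$ be a basis. After multiplying it by a power of $z$, we may assume that all the $\psi_j(P_i)$ are polynomial. Then the matrix $\Psi$ with columns $\psi(P_1),\dots,\psi(P_\nu)$ has rank $\rho$, and its entries are $E$-functions in $K[[z]]$.

Define the matrix $\Gamma$ over $\cL$ by $P_j'=\sum_i\Gamma_{ij}P_i$. By~\eqref{derivative}, the relation~\eqref{horizontal} holds. When $\cN$ is identified with $K(z)^\nu$ by means of our basis, the operator $\theta$ of Section~\ref{sec_mult} becomes $z^g\,d/dz$.

Let $p_0\in K^N$ be the first non-zero Taylor coefficient of $P_1$ at $z=1$. If $\rho=0$, then $\Lambda P_1=0$ by~\eqref{evaluation}, so $\Lambda p_0=0$, and we may take for $p$ a fixed integral multiple of $p_0$. From now on we assume $\rho\geq1$.

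\emph{Step 3. Siegel's lemma.}
Let $n$ be a large integer. In the rest of the proof, neither the implied constants nor the meaning of ``large'' depend on $n$ or $w$. Put
$$
\varepsilon=\frac1{4\nu^2},\qquad T=\left\lfloor(1-\varepsilon)\frac{\nu n}{\rho}\right\rfloor.
$$
Then $T=O(n)$, and $T\geq7\lambda n$ by~\eqref{slope}. We look for $P=\sum_ja_jP_j$ with
$$
a_j(z)=\sum_{i=0}^{n-1}\frac{n!}{i!}\,\alpha_{ij}z^i,\qquad\alpha_{ij}\in\OK.
$$
If a row of $\Psi$ has entries $\sum_tf_{j,t}z^t/t!$, the corresponding coordinate of $\psi(P)=\Psi a$ is
\begin{equation}\label{remainder}
n!\sum_{t\geq0}\beta_t\frac{z^t}{t!},\qquad\beta_t=\sum_{j=1}^\nu\ \sum_{i=0}^{\min(t,n-1)}\binom ti\alpha_{ij}f_{j,t-i}.
\end{equation}
Fix $\rho$ rows of $\Psi$ which are linearly independent over $K((z))$, and for each of them require $\beta_t=0$ for $t<T$. These are at most $(1-\varepsilon)\nu n$ linear equations in $\nu n$ unknowns. After clearing denominators, their coefficients lie in $\OK$ and have conjugates bounded by $e^{O(n)}$. By Siegel's lemma over $\OK$, there is a non-zero solution with $\|\alpha_{ij}\|\leq e^{O(n)}$. The remaining rows of $\Psi$ are fixed $K((z))$-linear combinations of the chosen ones, so
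\begin{equation}\label{vanishing}
\ord_0\psi(P)\geq T-O(1).
\end{equation}

\emph{Step 4. Non-vanishing.}
Let $\cN'$ be the span of $P,\theta P,\theta^2P,\dots$. It is a non-zero subspace of $\cN$, stable under differentiation. Lemma~\ref{lem_mult} and~\eqref{vanishing} give
$$
\rho(\cN')\,T\leq n\dim\cN'+O(1).
$$
If $\cN'\neq\cN$, then~\eqref{stable} yields $(1+\nu^{-2})(1-\varepsilon)n\leq n+O(1)$, which is false for large $n$. So $\cN'=\cN$. Hence $\Delta=\det(a,\theta a,\dots,\theta^{\nu-1}a)$ is a non-zero polynomial, and by Lemma~\ref{lem_mult} again
$$
\ord_1\Delta\leq\deg\Delta-\ord_0\Delta\leq\nu n-\rho T+O(1)\leq\frac n4+O(1).
$$
By Cramer's rule there are polynomials $u_l$ such that
\begin{equation}\label{Cramer}
\Delta P_1=\sum_{l=0}^{\nu-1}u_l\,\theta^lP.
\end{equation}

Now let $p_0\cdot w\neq0$. Then the function $\Delta\,(P_1\cdot w)$ has order at most $n/4+O(1)$ at $z=1$. We claim that there is $l$, $0\leq l\leq n$, with
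\begin{equation}\label{nonzero}
(\theta^lP)(1)\cdot w\neq0.
\end{equation}
Otherwise $P\cdot w$ would vanish at $1$ to order greater than $n$. By~\eqref{Cramer}, the order of $\Delta\,(P_1\cdot w)$ would then exceed $n-\nu$, which is impossible for large $n$.

\emph{Step 5. Estimates.}
Let $d_0$ be a positive integer which clears the denominators of the coefficients of $z^g\Gamma$ and of the vectors $P_j(1)\in K^N$. With $l$ as in~\eqref{nonzero}, put
$$
p=d_0^{\,l+1}(\theta^lP)(1)\in\OK^N.
$$
Thus $p\cdot w\neq0$. The polynomial vectors $a,\theta a,\dots,\theta^na$ have degree $O(n)$. So each application of $\theta$ multiplies the largest conjugate of their coefficients by at most $O(n)$. For $a$ itself this quantity is at most $n!\,e^{O(n)}$. Therefore
$$
\|p\|\leq n^{2n}e^{O(n)}\leq n^{3n}.
$$

In~\eqref{remainder} we have $|\beta_t|\leq e^{O(n+t)}$, for every row of $\Psi$. Together with~\eqref{vanishing} and $n\leq T=O(n)$, this gives, for $|z|\leq2$,
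$$
|\psi(P)(z)|\leq\frac{n!}{T!}\,e^{O(n)}\leq n^{n-T}e^{O(n)}.
$$
By~\eqref{evaluation}, a bound of the same form holds for $\Lambda P$ on $|z-1|\leq1/2$. We apply $z^g\,d/dz$ to $\Lambda P$ a total of $l$ times, reducing the radius by $1/(2n)$ each time. By Cauchy's inequality each step costs a factor $O(n)$. Since $\Lambda$ is constant and $T\geq7\lambda n$, we obtain
$$
|\Lambda p|\leq n^{2n-T}e^{O(n)}\leq n^{-4\lambda n}.
$$
Finally, given a large $H$, take the largest $n$ with $3n\log n\leq H$. Then $H\leq4n\log n$, and $p$ has the required properties.
\end{proof}

\section{Spaces of small polynomials}\label{sec_small}

No $E$-function occurs in this section. We consider a relation
\begin{equation}\label{relation}
\xi_1\eta_1+\dots+\xi_t\eta_t=0,\qquad t\geq1,
\end{equation}
where $\xi_1,\dots,\xi_t\in\C$ are linearly independent over $\Qb$, and $\eta_1,\dots,\eta_t$ are non-zero elements of $\bR(\cH)$. Let $K$, $y_H\in K^r$ and $Q_{i,j}$ be as in Definition~\ref{def_rapid} for the numbers $\eta_i$, with $K$ and $y_H$ independent of $i$. Put $\kappa=[K:\Q]$.

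Choose a sequence $H_k\to\infty$ in $\cH$, write $y_k$ for $y_{H_k}$, and fix an integer $b\geq\kappa$ such that
\begin{equation}\label{def_b}
\kappa h(y_k)\leq bH_k\quad\text{for all }k.
\end{equation}
If $P\in K[X]=K[X_1,\dots,X_r]$ and $P(y_k)\neq0$, then the trivial upper bound and~\eqref{Liouville} give
$$
\bigl|\log|P(y_k)|\bigr|\leq bH_k\deg P+O_P(1).
$$
The ring $K[X]$ is countable. So, after a diagonal extraction, we may assume that each $P\in K[X]$ either vanishes at $y_k$ for all large $k$, or is non-zero at $y_k$ for all large $k$ and has a limit
$$
v(P)=-\lim_{k\to\infty}\frac{\log|P(y_k)|}{H_k},\qquad|v(P)|\leq b\deg P.
$$
The polynomials of the first kind form a prime ideal. Let $\cA$ be the quotient of $K[X]$ by this ideal. With $v(0)=+\infty$, the function $v$ is a valuation on $\cA$, trivial on $K$.

We denote by $\cA_D$ the image in $\cA$ of the polynomials of degree at most $D$. Tensor products are taken over $K$. For $P\in\cA\otimes\C$, the numbers $P(y_k)$ are well defined for large $k$.

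\begin{lemma}\label{lem_injective}
Let $R_1,\dots,R_t\in\cA$ satisfy $v(R_i)=0$. Let $\tau$ be a real number, and let $\fa$ be the $K$-subspace of $\cA$ defined by $v>\tau$. Then multiplication by $\Theta=\sum_iR_i\otimes\xi_i$ induces an injective endomorphism of $(\cA/\fa)\otimes\C$.
\end{lemma}

\begin{proof}
The endomorphism is well defined because $R_i\fa\subset\fa$. Let $\gr\cA=\bigoplus_s\cA^{\geq s}/\cA^{>s}$ be the graded algebra of $v$. It is a domain, since $v$ is a valuation. The classes $\bar R_i$ of the $R_i$ in degree $0$ are non-zero. Put $\bar\Theta=\sum_i\bar R_i\otimes\xi_i$.

We claim that $\bar\Theta$ is not a zero divisor in $(\gr\cA)\otimes\C$. It suffices to prove this in $\mathcal B\otimes\C$, for every finitely generated $K$-subalgebra $\mathcal B$ of $\gr\cA$ containing the $\bar R_i$. The ring $\mathcal B\otimes\C$ is reduced. It is the coordinate ring of an affine variety whose irreducible components are defined over $\Qb$ and are conjugate over $K$. If $\bar\Theta$ were a zero divisor, it would vanish on one of these components. At each algebraic point $y$ of this component we would have $\sum_i\bar R_i(y)\xi_i=0$, hence $\bar R_1(y)=0$, by the linear independence of the $\xi_i$. So $\bar R_1$ would vanish on this component and on its conjugates. This contradicts $\bar R_1\neq0$ and proves the claim.

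Now let $P\in\cA\otimes\C$ lie outside $\fa\otimes\C$. A valuation trivial on $K$ takes only finitely many values on a finite-dimensional $K$-space. So there is $s\leq\tau$ such that $P$ lies in $\cA^{\geq s}\otimes\C$ and has a non-zero class $\bar P$ in degree $s$. The class of $\Theta P$ in degree $s$ is $\bar\Theta\bar P\neq0$. Hence $\Theta P\notin\fa\otimes\C$.
\end{proof}

\begin{proposition}\label{prop_small}
Fix an integer $M\geq1$. For every integer $D\geq1$ there is a subspace $U_D$ of $\cA_D\otimes\C$, defined over $K(\xi_1,\dots,\xi_t)$, with the following properties.
\begin{enumerate}
\item Each $P\in U_D$ satisfies $P(y_k)=O(e^{-MDH_k})$ as $k\to\infty$.
\item The codimension of $U_D$ is $o(\dim_K\cA_D)$ as $D\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $J=(M+b)D+1$, and let $\fa\subset\cA$ be defined by $v>MD$. Let $R_i$ be the class of $Q_{i,J}$. As $R_i(y_k)\to\eta_i\neq0$, we have $v(R_i)=0$. By~\eqref{relation}, the element $\Theta=\sum_iR_i\otimes\xi_i$ satisfies
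\begin{equation}\label{Theta_small}
\Theta(y_k)=\sum_i\xi_i\bigl(Q_{i,J}(y_k)-\eta_i\bigr)=O(e^{-JH_k}).
\end{equation}

For $s\geq0$, let $W_s$ be the $K$-subspace of $\cA/\fa$ spanned by the classes of the products
\begin{equation}\label{products}
S\,R_{i_1}\cdots R_{i_a},\qquad S\in\cA_D,\quad0\leq a\leq s.
\end{equation}
These spaces increase with $s$. We are going to bound the dimension of $W_D$.

Let $\gamma\geq1$ be the least integer such that $\deg Q_{i,j}\leq\gamma j$ for all $i$ and all $j\leq J$. Then $\gamma=O(D^\varepsilon)$ for every $\varepsilon>0$. Write $R_i=\sum_{j=0}^{J-1}R_{i,j}$, where $R_{i,0}=Q_{i,1}$ and $R_{i,j}=Q_{i,j+1}-Q_{i,j}$ for $j\geq1$. By Definition~\ref{def_rapid},
$$
v(R_{i,j})\geq j,\qquad\deg R_{i,j}\leq\gamma(j+1).
$$
A product~\eqref{products} with $a\leq D$ is a sum of terms $S\,R_{i_1,j_1}\cdots R_{i_a,j_a}$. If $j_1+\dots+j_a\geq J$, such a term has valuation at least $J-bD>MD$, so it lies in $\fa$. Otherwise its degree is at most $D+\gamma(J-1+D)\leq\gamma(M+b+2)D$. By Hilbert's theorem, $\dim\cA_D$ is for large $D$ a polynomial in $D$ of degree at most $r$. Hence
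$$
\dim W_D\leq\dim\cA_{\gamma(M+b+2)D}=O(\gamma^r\dim\cA_D).
$$
So there is $s<D$ such that
\begin{equation}\label{increment}
\dim W_{s+1}-\dim W_s\leq\frac{\dim W_D}D=o(\dim\cA_D).
\end{equation}

Multiplication by $\Theta$ maps $W_s\otimes\C$ into $W_{s+1}\otimes\C$, and it is injective by Lemma~\ref{lem_injective}. Let $U_D$ be the kernel of the natural map
$$
\cA_D\otimes\C\longrightarrow(W_{s+1}\otimes\C)\big/\Theta(W_s\otimes\C).
$$
This subspace is defined over $K(\xi_1,\dots,\xi_t)$, and~\eqref{increment} gives the second assertion.

Any $P\in U_D$ can be written as $\Theta P_1+P_2$, where $P_1$ is a complex linear combination of products~\eqref{products} and $P_2\in\fa\otimes\C$. These products have valuation at least $-bD$, so $P_1(y_k)=O(e^{(bD+1)H_k})$. Also $P_2(y_k)=O(e^{-MDH_k})$. The first assertion now follows from~\eqref{Theta_small} and the choice of $J$.
\end{proof}

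\section{Proofs of the main theorems}\label{sec_proofs}

The $E$-functions form a $\Qb$-algebra, stable under differentiation and under $z\mapsto\alpha z$ for algebraic $\alpha$. Each of them has its coefficients in a number field. So $\bE$ is the field of fractions of the ring of their values at $1$. We use the following theorem of Andr\'e~\cite[\S4]{Andre}: \emph{every $E$-function is annihilated by a monic linear differential operator with coefficients in $\Qb[z,1/z]$.}

\begin{proof}[Proof of Theorem~\ref{theo_criterion}]
Assume that the theorem is false. Then there is a relation~\eqref{relation} in which $\xi_i=E_i(1)$ for some $E$-functions $E_i$. By Andr\'e's theorem, the $E_i$ and finitely many of their derivatives form a solution of a first order differential system over $\Qb[z,1/z]$. We use the notation of Section~\ref{sec_small}, taking $K$ large enough to contain the coefficients of this system and of the $E_i$. Put
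$$
M=2b+2,\qquad\lambda=3b+1.
$$

By Proposition~\ref{prop_small}, we can fix $D$ so large that $N=\dim\cA_D$ and the codimension $\mu$ of $U_D$ satisfy $N\geq20\lambda\mu$. Note that $\mu\geq1$, because the constant $1$ does not belong to $U_D$. Choose a basis of $\cA_D$ made of monomials of degree at most $D$, and use it to identify $\cA_D\otimes\C$ with $\C^N$. Let $w_k\in K^N$ be the vector of the values of these monomials at $y_k$. By~\eqref{def_b}, we have $|w_k|\leq e^{bDH_k}$.

The space $U_D$ is the kernel of a $\mu\times N$ matrix $\Lambda$ with entries in $K[\xi_1,\dots,\xi_t]$. The monomials of bounded degree in the components of our solution are $E$-functions in $K[[z]]$, and together they satisfy a first order system over $K[z,1/z]$. So Proposition~\ref{prop_aux} applies to $\Lambda$, with the same field $K$. The vector $p_0$ which it provides is a non-zero element of $\cA_D$. By the definition of $\cA$, we have $p_0\cdot w_k\neq0$ for all large $k$.

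We apply Proposition~\ref{prop_aux} with $H=DH_k$ and $w=w_k$. For all large $k$ we obtain $p_k\in\OK^N$ with
$$
\|p_k\|\leq e^{DH_k},\qquad|\Lambda p_k|\leq e^{-\lambda DH_k},\qquad p_k\cdot w_k\neq0.
$$
The number $p_k\cdot w_k$ is the value at $y_k$ of a polynomial of degree at most $D$ with coefficient vector $p_k$. Hence~\eqref{Liouville} and~\eqref{def_b} give
\begin{equation}\label{lower}
\log|p_k\cdot w_k|\geq-2bDH_k-\kappa\log N.
\end{equation}

On the other hand, write $p_k=u_k+u_k'$, with $u_k\in U_D$ and $u_k'$ in a fixed complement of $U_D$. Then $|u_k|=O(e^{DH_k})$, and $|u_k'|=O(e^{-\lambda DH_k})$ because $\Lambda$ is injective on the complement. Applying the first assertion of Proposition~\ref{prop_small} to a fixed basis of $U_D$, we find
$$
|p_k\cdot w_k|=O\bigl(e^{(1-M)DH_k}+e^{(b-\lambda)DH_k}\bigr)=O\bigl(e^{-(2b+1)DH_k}\bigr).
$$
For large $k$ this contradicts~\eqref{lower}.
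\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_orbits}]
Let $(x_k)$ be a convergent orbit satisfying~\eqref{order}, for an iteration of degree $d$. Let $K$ be a number field over which $\Phi$ and $x_0$ are defined, and let $\eta$ be a coordinate of $x_\infty$. Put
$$
u_k=\frac1{\varphi_0(x_k)},\qquad v_k=x_{k+1}-x_k,\qquad y_k=(x_k,u_k,v_k)\in K^{2r+1}.
$$
Then $h(y_k)=O(h(x_k)+1)$ and $|v_k|=O(\exp(-c\delta^k))$. We claim that there are polynomials $Q_j$ over $K$, of degree $O(j\log(j+1))$, such that for each $j$
\begin{equation}\label{claim}
|\eta-Q_j(y_k)|\leq\exp(-j\delta^k)\quad\text{for all large }k.
\end{equation}
The iterates of $\Phi$ may have too large a degree for this purpose, so we expand them in powers of $v_k$ and truncate.

For a multi-index $\alpha$, the coordinates of $\partial^\alpha\Phi/\alpha!$ are quotients of polynomials of degree at most $(|\alpha|+1)d$ by $\varphi_0^{|\alpha|+1}$; here $|\alpha|$ is the sum of the entries of $\alpha$. So the Taylor expansion of $\Phi$ has the form
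$$
\Phi(x+w)=\Phi(x)+\sum_{|\alpha|\geq1}a_\alpha\bigl(x,1/\varphi_0(x)\bigr)\,w^\alpha,
$$
where $a_\alpha\in K[X,U]^r$ has degree at most $c_2|\alpha|$, with $c_2=2(d+1)$. Define
$$
t_0(x,v)=0,\qquad t_{i+1}(x,v)=v+\Phi\bigl(x+t_i(x,v)\bigr)-\Phi(x).
$$
By induction, $t_i$ is holomorphic near $(x_\infty,0)$, it vanishes for $v=0$, and $x_{k+i}=x_k+t_i(x_k,v_k)$ for large $k$. Its Taylor series in $v$ is obtained by putting $X=x$, $U=1/\varphi_0(x)$, $V=v$ in the series $T_i\in K[X,U][[V]]^r$ defined by
$$
T_0=0,\qquad T_{i+1}=V+\sum_{|\alpha|\geq1}a_\alpha(X,U)\,T_i^\alpha.
$$
The coefficient of $V^\beta$ in $T_i$ has degree at most $c_2i|\beta|$. Indeed, $T_i$ has no constant term, so $a_\alpha T_i^\alpha$ contributes to $V^\beta$ only if $|\alpha|\leq|\beta|$. By induction, this contribution has degree at most $c_2|\alpha|+c_2i|\beta|\leq c_2(i+1)|\beta|$.

Given $j$, let $i\geq1$ be the least integer with $c\delta^i\geq j+1$, and let $J=\lceil(j+1)/c\rceil$. Let $Q_j$ be the coordinate of $X+T_i$ corresponding to $\eta$, with the terms of degree greater than $J$ in $V$ removed. Then
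$$
\deg Q_j\leq(c_2i+1)J=O(j\log(j+1)).
$$
As $k\to\infty$, with $j$ fixed, Taylor's formula near $(x_\infty,0)$ gives
$$
|\eta-Q_j(y_k)|\leq|x_\infty-x_{k+i}|+O\bigl(|v_k|^{J+1}\bigr)=O\bigl(\exp(-(j+1)\delta^k)\bigr).
$$
This proves~\eqref{claim}.

Assume now that $h(x_k)=O(\delta^k)$. For $H\geq1$, let $k$ be the least non-negative integer with $\delta^k\geq H$, and put $y_H=y_k$. Then $h(y_H)=O(H)$, and~\eqref{claim} shows that $\eta\in\bR([1,\infty))$. Thus $\bL$ lies in the field of fractions of $\bR([1,\infty))$, and the first assertion follows from Theorem~\ref{theo_criterion}.

For the second assertion, assume that $h(x_k)/\delta^k$ is bounded on an infinite set $\mathcal K$ of indices. By~\eqref{claim}, every coordinate of $x_\infty$ is then $\cH$-rapid for $\cH=\{\delta^k:k\in\mathcal K\}$. By Theorem~\ref{theo_criterion}, it is algebraic or transcendental over $\bE$.
\end{proof}

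\begin{proof}[Proof of Theorem~\ref{theo_Mahler}]
In view of the preceding proof, it suffices to show that each coordinate $\eta$ of the vector~\eqref{value} lies in $\bR([1,\infty))$. Let the orbit satisfy~\eqref{order}, with $x_\infty=0$ and $h(x_k)=O(\delta^k)$. Put $A_k=A(x_0)\cdots A(x_{k-1})$. Estimating this product at each place of a number field containing all the data, we get
$$
h(A_k)\leq\sum_{i<k}\bigl(h(A(x_i))+O(1)\bigr)=O\Bigl(\sum_{i<k}\delta^i\Bigr)=O(\delta^k).
$$
In particular, $|A_k|\leq\exp(c_3\delta^k)$ for some $c_3>0$.

Let $y_k=(x_k,A_k)$, so that $h(y_k)=O(\delta^k)$. Given $j$, put $J=\lceil(j+1+c_3)/c\rceil$, and let $f_J$ be the Taylor polynomial of $f$ of degree $J$. For a matrix $Y$ of indeterminates, let $Q_j(X,Y)$ be the coordinate of $Yf_J(X)$ corresponding to $\eta$. Then $\deg Q_j=O(j)$, and by~\eqref{value}
$$
|\eta-Q_j(y_k)|=O\bigl(|A_k|\,|x_k|^{J+1}\bigr)=O\bigl(\exp(-(j+1)\delta^k)\bigr).
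$$
So~\eqref{claim} holds for these $y_k$ and $Q_j$, and we conclude as in the proof of Theorem~\ref{theo_orbits}.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AF_Liouville} B.~Adamczewski, C.~Faverjon, ``A Liouville-type inequality for values of Mahler $M$-functions'', preprint, 2026, arXiv:2604.08208.

\bibitem{AF_Siegel} B.~Adamczewski, C.~Faverjon, ``The Siegel--Shidlovskii method revisited'', preprint, 2026, arXiv:2611.02907.

\bibitem{AF_disjoint} B.~Adamczewski, C.~Faverjon, ``Linear disjointness and values of Mahler $M$-functions'', preprint, 2026, arXiv:2611.12396.

\bibitem{Andre} Y.~Andr\'e, ``S\'eries Gevrey de type arithm\'etique, I. Th\'eor\`emes de puret\'e et de dualit\'e'', Ann. of Math. 151 (2000), 705--740.

\bibitem{Becker} P.-G.~Becker, ``Transcendence of the values of functions satisfying generalized Mahler type functional equations'', J. reine angew. Math. 440 (1993), 111--128.

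\bibitem{Beukers} F.~Beukers, ``A refined version of the Siegel--Shidlovskii theorem'', Ann. of Math. 163 (2006), 369--379.

\bibitem{BB} J.~M.~Borwein, P.~B.~Borwein, ``Pi and the AGM'', Wiley, New York, 1987.

\bibitem{Brent} R.~P.~Brent, ``Fast multiple-precision evaluation of elementary functions'', J. ACM 23 (1976), 242--251.

\bibitem{Chudnovsky} G.~V.~Chudnovsky, ``On some applications of diophantine approximations'', Proc. Nat. Acad. Sci. USA 81 (1984), 1926--1930.

\bibitem{CZ} P.~Corvaja, U.~Zannier, ``$S$-unit points on analytic hypersurfaces'', Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 76--92.

\bibitem{DS} J.~L.~Davison, J.~O.~Shallit, ``Continued fractions for some alternating series'', Monatsh. Math. 111 (1991), 119--126.

\bibitem{FW} G.~Faltings, G.~W\"ustholz, ``Diophantine approximations on projective spaces'', Invent. Math. 116 (1994), 109--138.

\bibitem{FR_Liouville} S.~Fischler, T.~Rivoal, ``Values of $E$-functions are not Liouville numbers'', J. \'Ec. polytech. Math. 11 (2024), 1--18.

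\bibitem{FR_Roth} S.~Fischler, T.~Rivoal, ``Rational approximations to values of $E$-functions'', arXiv:2312.12043.

\bibitem{Lehmer} D.~H.~Lehmer, ``On the compounding of certain means'', J. Math. Anal. Appl. 36 (1971), 183--200.

\bibitem{Mahler} K.~Mahler, ``Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen'', Math. Ann. 101 (1929), 342--366.

\bibitem{Salamin} E.~Salamin, ``Computation of $\pi$ using arithmetic-geometric mean'', Math. Comp. 30 (1976), 565--570.

\bibitem{Shidlovskii} A.~B.~Shidlovskii, ``Transcendental Numbers'', de Gruyter Studies in Mathematics 12, Berlin, 1989.

\bibitem{Topfer} Th.~T\"opfer, ``Algebraic independence of the values of generalized Mahler functions'', Acta Arith. 70 (1995), 161--181.

\bibitem{Zorin} E.~Zorin, ``Algebraic independence and normality of the values of Mahler functions'', arXiv preprint, 2013.

\bibitem{Zudilin} W.~Zudilin, ``On rational approximations of values of a certain class of entire functions'', Sb. Math. 186 (1995), 555--590.

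\end{thebibliography}
}

\end{document}
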